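\documentclass[reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{examp}[thm]{Example}
\newtheorem{ques}{Question}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{assumption}[thm]{Assumption}

\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\length}{length}

\begin{document}
\title[Irregular $K$-trivial threefolds up to \'etale covers]{Irregular threefolds with numerically trivial canonical divisor, up to \'etale covers}
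\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Beauville--Bogomolov decomposition holds for all smooth irregular threefolds with numerically trivial canonical divisor in characteristic $p$ if and only if $p\ge 23$. For $p=13,17,19$ we determine all the exceptions: they are built from one explicit singular K3 surface. For $p=5,7,11$ we construct examples whose Albanese fibers are non-normal rational surfaces. The classification for $p\ge13$ extends to any dimension when the Albanese fibers have dimension at most two. The main ingredient is that a regular surface with numerically trivial canonical divisor over an arbitrary field is geometrically normal if $p\ge13$ and smooth if $p\ge23$. Both bounds are optimal.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}
Call a projective variety $X$ \emph{$K$-trivial} if $K_X\equiv0$, and \emph{irregular} if its Albanese morphism $a_X\colon X\to A$ is not constant. By the Beauville--Bogomolov decomposition \cite{Bea83}, a smooth irregular $K$-trivial complex threefold has a finite \'etale cover which is either an abelian threefold or the product of an elliptic curve and a K3 surface. In characteristic $p$, the corresponding statement for surfaces holds exactly when $p\ge5$ \cite{BM77,BM76}. The exceptions are the quasi-bielliptic surfaces, and the bound on $p$ comes from Tate's theorem on regular curves of genus one \cite{Tat52}.

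Irregular $K$-trivial threefolds in characteristic $p$ were studied by Chen, Wang and Zhang \cite[Theorem~1.1]{CWZ24}, following \cite{PZ19,EP23,Eji23}. When the Albanese fibers are curves, they describe $X$ in detail, and singular fibers occur only for $p=2,3$. When the fibers are surfaces, $X$ is terminal and $p\ge5$, they prove that $X\cong(E\times F)/H$. Here $E$ is an elliptic curve, $H\subset E$ is a finite subgroup scheme and $F$ is a fiber. Fan and Zhang \cite{FZ26} have since shown that the Albanese morphism of a smooth $K$-trivial variety of any dimension becomes a product after an isogeny.

These results do not say what the surface $F$ is, or whether the cover can be taken \'etale. The difficulty is that $F$ need not be normal. Wang and Zhang \cite{WZ26} proved that regular $K$-trivial surfaces are geometrically integral for $p\ge7$. The torsion order of their canonical divisor is bounded in \cite{CWZ26}, where geometrically non-normal surfaces have to be allowed for in every characteristic. This leaves the following question.

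\begin{ques}
For which $p$ can the Albanese fibers of a smooth irregular $K$-trivial threefold be singular, or non-normal? For which $p$ does the complex classification remain true?
\end{ques}

We answer it by studying a regular $K$-trivial surface $S$ over an imperfect field. If the geometric singularities of $S$ are worse than rational double points, then $S$ is geometrically rational, and the singularities produce an anticanonical divisor $M$ which carries only constant functions. Let $Z$ be the union of the curves along which $S$ is not smooth. For $p\ge13$ we argue as follows.
\begin{itemize}
\item The intersection form of $S$ is even. With adjunction on the first Frobenius base change, this shows that no component of $Z$, and no pair of negative components, supports a divisor of positive square.
\item $Z$ contains no fiber of an elliptic fibration, because Kodaira fibers have log canonical threshold at least $1/6$.
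\item The remaining configurations, and the isolated non-rational singularities, would give non-constant functions on $M$.
\end{itemize}
Only K3 surfaces with one point of type $A_{p-1}$ are left, and we classify those with a vector field.

To state the result, consider the elliptic K3 surfaces
\begin{equation}\label{eq:Fp}
y^2=x^3+t^5x+t\ \ (p=13),\qquad y^2=x^3+t^7x+t^2\ \ (p=17),\qquad y^2=x^3+t^7x+t\ \ (p=19).
\end{equation}
Each has one fiber of type $\mathrm I_p$. Let $F_p$ be obtained from the smooth minimal model by contracting the $p-1$ components of this fiber which miss the zero section.

\begin{thm}[see Section~\ref{sec:3folds}]\label{thm:main}
Let $k$ be an algebraically closed field of characteristic $p\ge5$. Let $X$ be an irregular $K$-trivial projective threefold over $k$ with $\QQ$-factorial terminal singularities. Then $X$ is smooth, and it has a finite \'etale cover of exactly one of the following types:
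\begin{itemize}
\item[\rm(I)] an abelian threefold;
\item[\rm(II)] $E\times F$, where $F$ is a smooth K3 surface;
\item[\rm(III)] $(E\times F)/H$, where $F$ is a non-smooth K3 surface with rational double points;
\item[\rm(IV)] $(E\times F)/H$, where $F$ is a rational surface, possibly non-normal.
\end{itemize}
Here $E$ is an elliptic curve, and $H\subset E$ is a nontrivial infinitesimal subgroup scheme which acts on $E$ by translations and on $F$ faithfully. Moreover:
\begin{itemize}
\item[\rm(1)] Type {\rm(III)} occurs if and only if $p\le19$.
\item[\rm(2)] Type {\rm(IV)} occurs if and only if $p\le11$. For each of $p=5,7,11$ it occurs with $F$ non-normal.
\item[\rm(3)] If $p\in\{13,17,19\}$, then in type {\rm(III)} we have $H\cong\mu_p$ and $F\cong F_p$.
\end{itemize}
\end{thm}

\begin{cor}\label{cor:BB}
Let $k$ be algebraically closed of characteristic $p>0$. Every smooth irregular $K$-trivial projective threefold over $k$ has a finite \'etale cover of type {\rm(I)} or {\rm(II)} if and only if $p\ge23$.
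\end{cor}

\begin{rmk}
(1) For $p\ge13$ the classification holds for smooth $K$-trivial varieties of any dimension with $\dim a_X(X)\ge\dim X-2$ (Theorem~\ref{thm:higher}).

(2) For $p=5,7,11$ we do not list all the pairs $(F,H)$. For $p=2,3$ we add nothing to the description in \cite{CWZ24}.

(3) Over $\mathbb C$, the equations \eqref{eq:Fp} define Kond\=o's K3 surfaces with automorphisms of order $13$, $17$ and $19$ \cite{Kon92}, whose uniqueness is due to Oguiso and Zhang \cite{OZ00}. Matsumoto \cite{Mat23} used reductions of such surfaces in showing that $\mu_p$ acts on some K3 surface with rational double points exactly when $p\le19$. The rational double points which can appear on geometric generic fibers were determined by Schr\"oer \cite{Sch08}. Our main task is to exclude all other singularities.
\end{rmk}

\subsection{Generic smoothness of fibrations in $K$-trivial surfaces}
The result on surfaces behind Theorem~\ref{thm:main} is a two-dimensional analog of Tate's theorem.

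\begin{thm}[see Section~\ref{sec:surfaces}]\label{thm:surface}
Let $S$ be a regular projective surface over a field $K$ of characteristic $p\ge13$, with $H^0(S,\cO_S)=K$ and $K_S\equiv0$. Then
\begin{itemize}
\item either $S$ is smooth over $K$;
\item or $p\in\{13,17,19\}$, and $S_{\bar K}$ is a K3 surface with exactly one singular point, which has type $A_{p-1}$.
\end{itemize}
\end{thm}

The generic Albanese fibers of our examples show that smoothness can fail for $p=19$ and that geometric normality can fail for $p=11$. In particular, among the primes $p\ge7$, Case~(C) of \cite[Theorem~1.1]{CWZ26} occurs exactly for $p=7$ and $p=11$.

\subsection{Notation and conventions}
\begin{itemize}
\item The field $k$ is algebraically closed of characteristic $p>0$, while $K$ may be imperfect. Varieties are integral, and \'etale covers are connected.
\item A \emph{fibration} is a projective morphism $f\colon X\to Y$ of normal varieties with $f_*\cO_X=\cO_Y$.
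\item Intersection numbers and the numbers $h^i$ are computed over the ground field.
\item A \emph{K3 surface with rational double points} is a projective surface with at most such singularities whose minimal resolution is a K3 surface.
\item The integral closure of an ideal $I$ is denoted by $\overline I$.
\end{itemize}

\section{Preparations}\label{sec:prep}

\subsection{The Albanese morphism}
We use the following results over $k$.

\begin{thm}[{\cite[Theorem~1.1]{CWZ24}}]\label{thm:CWZ}
Let $X$ be as in Theorem~\ref{thm:main}. Then $a_X$ is a fibration, and there is an isogeny $A'\to A$, with kernel $H$, such that $X\times_AA'\cong A'\times F$ and $X\cong(A'\times F)/H$ for a diagonal action. If $\dim F\le1$, then $F$ is a point or an elliptic curve.
\end{thm}

\begin{thm}[{\cite[Theorem~1.1 and Corollary~1.3]{FZ26}}]\label{thm:FZ}
Let $X$ be a smooth $K$-trivial projective variety. Then $a_X$ is a fibration, and there is an isogeny $A'\to A$ such that $X\times_AA'\cong A'\times F$ over $A'$, where $F=a_X^{-1}(0)$.
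\end{thm}

\begin{prop}[{\cite[Proposition~3.2]{EP23}}]\label{prop:EP}
A smooth $K$-trivial projective variety of maximal Albanese dimension is an abelian variety.
\end{prop}

\subsection{Curves and surfaces over imperfect fields}
\begin{prop}\label{prop:known}
Let $S$ be a regular projective variety over $K$ with $H^0(S,\cO_S)=K$.
\begin{itemize}
\item[\rm(1)] If $S$ is a $K$-trivial curve and $p\ge5$, then $S$ is smooth \cite{Tat52,PW22}.
\item[\rm(2)] If $K$ is the function field of a curve over $k$, then $S$ is geometrically integral \cite[Corollary~7.3]{Bad01}.
\item[\rm(3)] If $S$ is a $K$-trivial surface and $p\ge7$, then $S$ is geometrically integral \cite[Theorem~1.2]{WZ26}.
\item[\rm(4)] If $S$ is a surface, $(S,\Delta)$ is a log canonical $\QQ$-pair and $K_S+\Delta$ is nef, then $K_S+\Delta$ is semi-ample \cite[Theorem~1.1]{Tan20}.
\end{itemize}
\end{prop}
Theorem~\ref{thm:FZ} and Proposition~\ref{prop:known}(3) are not needed for threefolds.

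\subsection{Conductors under purely inseparable base changes}
The divisibility in the next lemma goes back to Tate \cite{Tat52}; see also \cite[Theorem~1.2]{PW22}.

\begin{lem}\label{lem:cond}
Let $K$ be $F$-finite and separably closed, with $p$ odd. Let $S$ be a normal geometrically integral $K$-variety, and let $Z$ be a prime divisor contained in its non-smooth locus.
\begin{itemize}
\item[\rm(1)] On the normalization $V$ of $S_{K^{1/p}}$, the prime divisor over $Z$ appears in the conductor with coefficient a positive multiple of $p-1$.
\item[\rm(2)] On the normalization $Y$ of $S_{\bar K}$, let the prime divisor over $Z$ have ramification index $e$ and coefficient $m$ in the conductor. Then $m\ge p-1$ and $m\ge(1-\frac1p)e$.
\end{itemize}
\end{lem}
\begin{proof}
(1) The coefficient is positive, since geometric regularity can be tested over $K^{1/p}$ \cite[$0_{\rm IV}$, 22.5.8]{EGA}. Filter $K^{1/p}/K$ by fields $K_j$ in steps of degree $p$, and let $R_j$ be the normalization of $\cO_{S,Z}\otimes_KK_j$. The rings $R_j\otimes_{K_j}K^{1/p}$ form a chain of Gorenstein rings. Conductors multiply along such a chain by duality, and they commute with flat base change.

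So it suffices to treat $R[\sigma]\subset R'$, where $R=R_j$, $R'=R_{j+1}$ and $K_{j+1}=K_j(\sigma)$. We have $R'=R[\theta]$ with $\theta^p\in R$, where $\theta$ is a uniformizer or lifts a generator of the residue extension. Put $\sigma'=d\sigma/d\theta$. Comparing Wronskians, we see that the matrix expressing $(\sigma^i)_{i<p}$ in the basis $(\theta^i)_{i<p}$ has determinant $\sigma'^{\,p(p-1)/2}$. Hence
\[
\length_R(R'/R[\sigma])=\tfrac{p-1}2\length_R(R'/\sigma'R').
\]
As $R[\sigma]$ is Gorenstein, the conductor has twice this colength in $R'$. So it is generated by $\sigma'^{\,p-1}$.

(2) Let $e'$ be the ramification index of $Y\to V$ over $Z$. Since $K(V)^p\subset K(S)$, we have $e\le pe'$. The conductor ideal of $Y\to S_{\bar K}$ is contained in that of $V_{\bar K}\to S_{\bar K}$. Thus $m\ge(p-1)e'$.
\end{proof}

\subsection{Adjunction on surfaces of index $p$}
Let $V$ be a normal projective surface over a field, such that $pD$ is Cartier for every Weil divisor $D$. Let $\mu\colon\tilde V\to V$ be the minimal resolution. For a prime divisor $\Gamma$ with strict transform $\tilde\Gamma$, put
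\[
d=h^0(\cO_{\tilde\Gamma}),\qquad \pair D\Gamma=\frac{p\,(D\cdot\Gamma)}{d}.
\]
Degrees of line bundles on $\tilde\Gamma$ are multiples of $d$. So $\pair D\Gamma$ is an integer, and it is divisible by $p$ whenever $\mu^*D$ has integer coefficients near $\tilde\Gamma$. Part (2) of the following lemma is a form of the classification of plt surface pairs (cf.\ \cite[Section~3.3]{Kol13}).

\begin{lem}\label{lem:adj}
{\rm(1)} We have $\pair{K_V+\Gamma}\Gamma\ge-2p$. If $\Gamma^2<0$, then $\pair{K_V}\Gamma\ge-p$.

{\rm(2)} If $\Gamma$ contains a singular point of $V$, then $\pair{K_V+\Gamma}\Gamma\ge-p-1$. If equality holds, then $\Gamma$ contains exactly one singular point $x$ of $V$, and $\mu^*D$ has integer coefficients over $x$ for every Weil divisor $D$ with $p\mid\pair D\Gamma$.
\end{lem}
\begin{proof}
Write $\mu^*(K_V+\Gamma)=K_{\tilde V}+\tilde\Gamma+B$ with $B=\sum b_jE_j$ exceptional. Since $K_{\tilde V}$ is $\mu$-nef, both $B$ and $\mu^*K_V-K_{\tilde V}$ are effective. As $(K_{\tilde V}+\tilde\Gamma)\cdot\tilde\Gamma\ge-2d$, we get
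\begin{equation}\label{eq:adj}
\pair{K_V+\Gamma}\Gamma\ge-2p+p\,(B\cdot\tilde\Gamma)/d.
\end{equation}
If $\Gamma^2<0$, then $\tilde\Gamma^2\le-d$, so $K_V\cdot\Gamma\ge K_{\tilde V}\cdot\tilde\Gamma\ge-d$. This proves (1).

For (2) we may assume $B\cdot\tilde\Gamma<d$, since otherwise \eqref{eq:adj} gives strict inequality. Put $E_0=\tilde\Gamma$ and $b_0=1$, and define the integers
\[
r_j=h^0(\cO_{E_j}),\qquad n_j=-E_j^2/r_j,\qquad m_{lj}=E_l\cdot E_j/r_j.
\]
Suppose that $E_j$ is exceptional and $b_j<1$. Intersecting $\mu^*(K_V+\Gamma)$ with $E_j$ shows that $(K_{\tilde V}+E_j)\cdot E_j$ is negative, hence equal to $-2r_j$. Then $n_j\ge2$ by minimality, and
\begin{equation}\label{eq:chain}
\sum_{l\ne j}b_lm_{lj}=2-(1-b_j)n_j\le2b_j .
\end{equation}
An exceptional curve meeting $\tilde\Gamma$ has $b_j<1$, and therefore $b_j\ge\frac12$. So there is exactly one, say $E_1$, and $m_{01}=m_{10}=1$. In particular $\Gamma$ contains only one singular point $x$ of $V$.

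Suppose that we have found a chain $E_0,\dots,E_j$ with $b_0>\dots>b_j$. By \eqref{eq:chain}, the neighbors $E_l\ne E_{j-1}$ of $E_j$ satisfy $\sum b_lm_{lj}\le2b_j-b_{j-1}<b_j$. So each has $b_l<b_j$, and \eqref{eq:chain} for $E_l$ gives $m_{jl}=1$ and $b_l\ge b_j/2$. Hence there is at most one such neighbor, and it has $m_{lj}=1$. By induction the curves over $x$ form a chain $E_1,\dots,E_N$, with $m_{lj}=1$ for all neighbors.

The numbers $a_j=1-b_j$ satisfy $a_{j+1}=n_ja_j-a_{j-1}$, where $a_0=0$ and $a_{N+1}=1$. So $1/a_1$ is an integer. Also $pa_1\in\ZZ$ and $0<a_1<1$, whence $a_1=1/p$. Now \eqref{eq:adj} gives the inequality. Finally, let $g_j$ be the coefficient of $E_j$ in $\mu^*D$. Modulo $\ZZ$ we have $g_0\equiv0$, $g_1\equiv\pair D\Gamma/p$ and $g_{j+1}\equiv n_jg_j-g_{j-1}$. The last assertion follows.
\end{proof}

\subsection{A Brian\c con--Skoda type lemma}
We need the following variant of a result of Lipman and Teissier \cite{LT81}.

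\begin{lem}\label{lem:BS}
Let $(R,\fm)$ be the local ring of a normal Gorenstein surface at a closed point, and let $\nu\colon W\to\Spec R$ be a resolution. If $\fm\,\omega_R\subset\nu_*\omega_W$, then
\begin{equation}\label{eq:BS}
\fm\cdot\overline{I^2}\subset I\quad\text{for every parameter ideal }I\subset R.
\end{equation}
\end{lem}
\begin{proof}
Blowing up points of $W$ does not change $\nu_*\omega_W$, so we may assume that $I\cO_W=\cO_W(-D)$. The two generators of $I$ give an exact sequence
\[
0\to\omega_W\to\omega_W(-D)^{\oplus2}\to\omega_W(-2D)\to0.
\]
We have $R^1\nu_*\omega_W=0$ by \cite[Theorem~10.4]{Kol13}. Therefore $\fm\,\overline{I^2}\,\omega_R\subset\nu_*\omega_W(-2D)\subset I\omega_R$.
\end{proof}

\section{Regular $K$-trivial surfaces over imperfect fields}\label{sec:surfaces}
In this section we prove Theorem~\ref{thm:surface}. A surface as in that theorem descends to a finitely generated field, and it stays regular over the separable closure of that field. So we can work in the following setting.

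\begin{assumption}\label{ass}
The field $K$ is $F$-finite and separably closed of characteristic $p\ge5$, and $S$ is a regular, geometrically integral, projective surface over $K$ with $K_S\equiv0$.
\end{assumption}

Let $\bar S=S_{\bar K}$, let $Y$ be its normalization, and let $W\to Y$ be the minimal resolution. We denote by $\nu$ the map from $W$ to $\bar S$ or to $S$. The surface $\bar S$ is Gorenstein, and
\[
K_W+M=\nu^*K_S,
\]
where $M$ is an integral divisor whose image on $Y$ is the conductor. The negativity lemma gives $M\ge0$. We have $M=0$ if and only if $\bar S$ is normal with at most rational double points.

\subsection{The anticanonical divisor}
For normal $\bar S$, the next statement is close to Umezu's results \cite{Ume81}.

\begin{prop}\label{prop:rational}
If $M\ne0$, then $W$ is rational, $M\sim-K_W$ and $H^0(M,\cO_M)=\bar K$. In particular $M$ is connected.
\end{prop}
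\begin{proof}
We first note that every exceptional curve $E$ of $W\to Y$ is rational. Its valuation restricts to a divisorial valuation centered at a closed point of the regular surface $S$. This valuation is reached by finitely many point blow-ups, so its residue field is $K'(t)$ with $K'/K$ finite. Hence the function field of $E$ is purely inseparable over $\bar K(t)$.

Since $-K_W\equiv M>0$, the surface $W$ is birationally ruled. If it is not rational, it is ruled over a curve of positive genus, and a general fiber $\ell$ has $M\cdot\ell=2$. The exceptional components of $M$ are vertical because they are rational. The other components are vertical because their coefficients are at least $p-1>2$ (Lemma~\ref{lem:cond}). This is a contradiction.

So $W$ is rational, and $\nu^*K_S\sim0$. The last claim follows from $H^1(W,\cO_W(-M))=H^1(W,\omega_W)=0$.
\end{proof}

\subsection{Curves in the non-smooth locus}
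\begin{thm}\label{thm:normal}
Under Assumption~\ref{ass}, if $p\ge13$, then $\bar S$ is normal.
\end{thm}
\begin{proof}
Let $Z_1,\dots,Z_n$ be the prime divisors in the non-smooth locus of $S$. As $\bar S$ is Cohen--Macaulay, we must show that $n=0$. Assume that $n>0$; then $M\ne0$. Let $\bar C_i\subset W$ be the curve dominating $Z_i$, let $m_i$ be its coefficient in $M$, and let $e_i$ be its coefficient in $\nu^*Z_i$. By Lemma~\ref{lem:cond},
\begin{equation}\label{eq:me}
m_i\ge p-1,\qquad m_i\ge\bigl(1-\tfrac1p\bigr)e_i .
\end{equation}

\medskip\noindent{\bf Step 1.} \emph{After renumbering, one of the following holds:}
\begin{itemize}
\item[(a)] $Z_1^2>0$;
\item[(b)] $Z_1^2<0$, $Z_2^2<0$, and $\lambda=4(Z_1\cdot Z_2)^2/(Z_1^2Z_2^2)$ is at least $9$;
\item[(c)] there is a nef divisor $G=\sum n_iZ_i\ge0$ with connected support, $G^2=0$ and $n_1=1$;
\item[(d)] each connected component of $\bigcup Z_i$ is a configuration of type $A$, $D$ or $E$. More precisely, its curves are projective lines over fields of a common degree $d>1$, and its intersection matrix is $-d$ times the Cartan matrix.
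\end{itemize}

By adjunction $Z_i^2=-2\chi(\cO_{Z_i})$, so \emph{$Z_i^2$ is even}. If some $Z_i^2\ge0$, then (a) or (c) holds. Assume that all $Z_i^2<0$, and put $k_i=H^0(\cO_{Z_i})$ and $d_i=[k_i:K]$. Then $H^1(\cO_{Z_i})=0$ and $Z_i^2=-2d_i$, and $Z_i$ is an integral conic over $k_i$ \cite[Lemma~10.6]{Kol13}. As $k_i$ is separably closed and $p$ is odd, $Z_i\cong\PP^1_{k_i}$. A regular variety is smooth at its rational points, so $k_i\ne K$.

If $Z_i$ meets $Z_j$, then $a=Z_i\cdot Z_j/d_i$ and $b=Z_i\cdot Z_j/d_j$ are positive integers whose ratio is a power of $p$. So either $ab\ge9$, which is case (b), or $d_i=d_j$ and $a=b\le2$. Suppose that the latter always holds. A connected graph with at most double edges is either a Dynkin diagram or has an extended Dynkin diagram as a full subgraph. This gives (d) or (c).

\medskip\noindent{\bf Step 2.} \emph{Cases {\rm(a)} and {\rm(b)} do not occur.}

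Let $V$ be the normalization of $S_{K^{1/p}}$. The pullback to $V$ of a prime divisor of $S$ is a prime divisor or $p$ times one. So $pD$ is Cartier for every Weil divisor $D$ on $V$, and Lemma~\ref{lem:adj} applies. Let $C_i\subset V$ be the curve over $Z_i$. By Lemma~\ref{lem:cond},
\[
K_V\equiv-(p-1)C,\qquad C=\sum c_iC_i,\quad c_i\in\ZZ_{>0}.
\]
The integer $\pair{C_i}{C_i}$ equals $Z_i^2$ times a possibly negative power of $p$. So it is even.

In case (a) we have $\pair C{C_1}\ge\pair{C_1}{C_1}\ge2$, and thus
\[
-2p\le\pair{K_V+C_1}{C_1}\le-(p-2)\pair{C_1}{C_1}.
\]
This forces $\pair{C_1}{C_1}=2$. As $p\nmid2$, the curve $C_1$ contains a singular point of $V$. Lemma~\ref{lem:adj}(2) now gives $2(p-2)\le p+1$, which is false.

In case (b), put $u_i=-\pair{C_i}{C_i}\ge2$ for $i=1,2$. Lemma~\ref{lem:adj}(1) gives $(p-1)\pair C{C_i}\le p$, so $\pair C{C_i}\le1$. Therefore
\[
c_2\pair{C_2}{C_1}\le c_1u_1+1,\qquad c_1\pair{C_1}{C_2}\le c_2u_2+1,
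\]
and
\[
9\le\lambda=\frac{4\pair{C_2}{C_1}\pair{C_1}{C_2}}{u_1u_2}\le4\Bigl(1+\frac1{c_1u_1}\Bigr)\Bigl(1+\frac1{c_2u_2}\Bigr)\le9 .
\]
So equality holds throughout. That is, $c_i=1$, $u_i=2$, $\pair C{C_i}=1$ and $\pair{C_2}{C_1}=\pair{C_1}{C_2}=3$. It follows that $\pair{K_V+C_i}{C_i}=-p-1$.

Since $p\nmid3$, the curves $C_1$ and $C_2$ meet at a singular point $x$ of $V$. By Lemma~\ref{lem:adj}(2), it is the only singular point of $V$ on either curve. The divisor $D=3C_1+2C_2$ has $\pair D{C_1}=0$, so $\mu^*D$ has integer coefficients over $x$. Hence $p$ divides $\pair D{C_2}=5$, a contradiction.

\medskip\noindent{\bf Step 3.} \emph{Case {\rm(c)} does not occur.}

Apply Proposition~\ref{prop:known}(4) to $(S,\varepsilon G)$ for a small rational $\varepsilon>0$. We obtain a fibration from $S$ to a curve such that $G$ is a rational multiple of a fiber. Its generic fiber is a smooth curve of genus one by Proposition~\ref{prop:known}(1). So it induces an elliptic fibration on the rational surface $W$. Let $\sigma\colon W\to W_0$ be the relatively minimal model, and put $M_0=\sigma_*M\sim-K_{W_0}$. Then
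\[
M=\sigma^*M_0-K_{W/W_0}.
\]

By the canonical bundle formula, $M_0$ is numerically proportional to a fiber. So it is a sum of primitive divisors, each of which is a fiber divided by its multiplicity. Since $K_{W_0}^2=0$, the rational surface $W_0$ contains a $(-1)$-curve $\Gamma$, and $M_0\cdot\Gamma=1$. Hence $M_0$ is a single such divisor, that is, a curve from Kodaira's list. For every curve in that list, the pair $(W_0,\frac16M_0)$ is log canonical.

The divisors $\nu^*G$ and $\sigma^*M_0$ are both rational multiples of the fiber containing $\bar C_1$. Intersecting with $\sigma^*\Gamma$ shows that $\nu^*G$ is a positive integer multiple of $\sigma^*M_0$. So $\bar C_1$ has coefficient at most $e_1$ in $\sigma^*M_0$. From the decomposition $M=\frac56\sigma^*M_0+(\frac16\sigma^*M_0-K_{W/W_0})$ and \eqref{eq:me} we get
\[
m_1\le\tfrac56e_1+1\le\frac{5p}{6(p-1)}\,m_1+1 .
\]
Thus $(p-6)m_1\le6(p-1)$. As $m_1\ge p-1$, this gives $p\le12$, a contradiction.

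\medskip\noindent{\bf Step 4.} \emph{Case {\rm(d)} does not occur.}

The image of $M$ in $S$ is the union of $\bigcup Z_i$ and a finite set, and $M$ is connected. So $\bigcup Z_i$ is connected and equals this image. Let $\Theta$ be the divisor given by the highest root. Then $\nu^*(N\Theta)\ge M$ for $N\gg0$.

We claim that $H^0(\cO_{N\Theta})\to H^0(\cO_{Z_1})=k_1$ is surjective. One can pass from $Z_1$ to $N\Theta$ by adding one curve $Z_i$ at a time, through divisors $D=j\Theta+D'$ with $D'$ zero or a positive root. We have $\Theta\cdot Z_i\le0$ and $D'\cdot Z_i\le d$. So the kernel $\cO_{Z_i}(-D)$ of $\cO_{D+Z_i}\to\cO_D$ has degree at least $-1$ on $\PP^1_{k_i}$, and its $H^1$ vanishes. This proves the claim.

Choose $t\in k_1\setminus K$ and extend it to $N\Theta$. By Proposition~\ref{prop:rational}, its pullback to $M$ is a constant $\tau\in\bar K$. Let $\tilde t\in\cO_{S,Z_1}$ be a lift of the extension, let $h$ be a uniformizer of $\cO_{S,Z_1}$, and put
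\[
u=\tilde t-\tau\in\bar R:=\cO_{S,Z_1}\otimes_K\bar K.
\]
Then $\ord_{\bar C_1}(u)\ge m_1$, so $\ord_{\bar C_1}(u^3/h)\ge3m_1-e_1\ge m_1$ by \eqref{eq:me}. Hence $u^3/h$ lies in the conductor ideal, which is contained in $\bar R$. Reducing modulo $h$, we find that $(t\otimes1-1\otimes\tau)^3=0$ in $K(t)\otimes_K\bar K$. This is impossible, because $[K(t):K]\ge p>3$.
\end{proof}

\subsection{Isolated singularities}
\begin{prop}\label{prop:isolated}
Under Assumption~\ref{ass}, if $p\ge13$, then every singular point of $\bar S$ has type $A_{q-1}$, where $q>1$ is a power of $p$.
\end{prop}
\begin{proof}
By Theorem~\ref{thm:normal}, $\bar S$ is normal. Let $s\in\bar S$ be a singular point. If $M$ meets $\nu^{-1}(s)$, then all of $M$ lies over $s$, and by Proposition~\ref{prop:rational} every function in $\fm_s$ vanishes on the scheme $M$. So in any case $\fm_s\omega_{\bar S}\subset\nu_*\omega_W$ near $s$. By Lemma~\ref{lem:BS}, the ring $\cO_{\bar S,s}$ satisfies \eqref{eq:BS}.

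Let $\kappa$ be the residue field of $S$ at the image of $s$. For $K\subset L\subset\kappa$, let $R_L$ be the complete local ring of $S_L$ at the corresponding point. Its residue field is $\kappa$. It satisfies \eqref{eq:BS}, by faithful flatness and because integral closure of $\fm$-primary ideals commutes with completion. We show by induction on $[L:K]$ that
\begin{itemize}
\item[$(*)$] $R_L$ is regular, or its maximal ideal has generators $x,y,z$ with $xy=z^q$ for a power $q>1$ of $p$.
\end{itemize}
In the second case $R_L\cong\kappa[[x,y,z]]/(xy-z^q)$ for any choice of coefficient field. So $(*)$ for $L=\kappa$ proves the proposition.

The ring $R_K$ is regular. Suppose that $(R,\fm)=R_L$ satisfies $(*)$, and let $R'=R_{L(\sigma)}$ with $\sigma\in\kappa\setminus L$ and $\sigma^p\in L$. Subtracting from $\sigma$ a lift of $\sigma$ to $R$, we can write
\[
R'=R[u]/(u^p-g),\qquad g\in\fm .
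\]
Since $\kappa$ is separably closed and $p$ is odd, a binary quadratic form over $R$ or $R'$ with unit discriminant is a product of two independent linear forms, by Hensel's lemma.

\smallskip\noindent\emph{Case 1: $R$ is regular.} If $g\notin\fm^2$, then $R'$ is regular. If $g\in\fm^2$ has nondegenerate quadratic part, then $g=xy$ for suitable generators $x,y$ of $\fm$, and $(*)$ holds with $z=u$. We exclude the two other possibilities.

If $g\in\fm^3$, take $I=\fm R'$. Then $(u^{p-2})^p\in I^{3p-6}\subset I^{2p}$, so $u^{p-2}\in\overline{I^2}$. But $u^{p-1}\notin I$, contradicting \eqref{eq:BS}.

If the quadratic part of $g$ has rank one, then $g=\epsilon y^2+\alpha x^2y+\beta x^3$ for suitable generators $x,y$ of $\fm$, with $\alpha,\beta\in R$ and $\epsilon$ a unit. Take $I=(x,u^4)$. Then $R'/I\cong\kappa[y,u]/(y^2,u^4)$, so $yu^3\notin I$. On the other hand,
\[
\epsilon\,(yu^2)^2+\alpha x^2u^2\,(yu^2)+u^4(\beta x^3-u^p)=0 .
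\]
Here $\alpha x^2u^2\in I^2$, and the last term lies in $I^4$ because $p\ge12$. So $yu^2\in\overline{I^2}$, contradicting \eqref{eq:BS}.

\smallskip\noindent\emph{Case 2: $xy=z^q$ in $R$.} Suppose that $g\in(x,y,z^2)$, and take $I=(x+y,z^2)R'$. The elements $x,y$ are roots of $T^2-(x+y)T+z^q$, so $x,y,g\in\overline I$. Put $\zeta=xzu^{p-2}$. Then
\[
\zeta^{2p}=x^{2p}z^{2p}g^{2p-4}\in\overline{I^{5p-4}}\subset\overline{I^{4p}},
\]
so $\zeta\in\overline{I^2}$. But $R'/I$ is free over $\kappa[x,z]/(x^2,z^2)$ with basis $1,u,\dots,u^{p-1}$. So $u\zeta\notin I$, contradicting \eqref{eq:BS}.

Hence $g=\epsilon z+\alpha x+\beta y$ with $\epsilon$ a unit. The maximal ideal of $R'$ is then $(x,y,u)$, and
\[
u^{pq}=(\alpha^qx^{q-2})\,x^2+\epsilon^q\,xy+(\beta^qy^{q-2})\,y^2 .
\]
The right side factors as $x'y'$ with $(x',y')=(x,y)$. This proves $(*)$ for $R'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surface}]
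By Proposition~\ref{prop:known}, we may work under Assumption~\ref{ass}. By Theorem~\ref{thm:normal} and Proposition~\ref{prop:isolated}, $\bar S$ has only singular points of types $A_{q_j-1}$, where the $q_j>1$ are powers of $p$. So $K_W\equiv0$, and $\sum(q_j-1)\le b_2(W)-1$. By \cite{BM77}, $b_2(W)=22$ if $W$ is a K3 surface, and $b_2(W)\le10$ otherwise. As $p\ge13$, a singular point can exist only if $W$ is a K3 surface. It is then unique, with $q_1=p\le19$.
\end{proof}

\section{K3 surfaces with points of type $A_{p-1}$}\label{sec:K3}
From now on we work over $k$, with $p\ge5$.

\subsection{Construction}
\begin{examp}\label{ex:K3}
Consider the Weierstrass surfaces $y^2=x^3+t^ix+t^j$ over $\PP^1$ with the following data.
\[
\begin{array}{c|c|c|c|c}
p&(i,j)&t=0&t\ne0,\infty&t=\infty\\\hline
5&(0,10)&\text{smooth}&4\,\mathrm I_5&\mathrm{IV}\\
7&(7,0)&\text{smooth}&3\,\mathrm I_7&\mathrm{III}\\
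11&(0,11)&\text{smooth}&2\,\mathrm I_{11}&\mathrm{II}\\
13&(5,1)&\mathrm{II}&\mathrm I_{13}&\mathrm{III}^*\\
17&(7,2)&\mathrm{IV}&\mathrm I_{17}&\mathrm{III}\\
19&(7,1)&\mathrm{II}&\mathrm I_{19}&\mathrm{III}
\end{array}
\]
The fiber types are read off from the orders of $t^i$, $t^j$ and $4t^{3i}+27t^{2j}$. These are K3 surfaces with rational double points. As $3i\equiv2j\pmod p$, the group $\mu_p$ acts with weights $(6,2j,3j)$ on $(t,x,y)$. It fixes no point with $t\ne0,\infty$.

The Jacobian subscheme of a singular point is $\mu_p$-stable. If its length is less than $p$, then the point is fixed, and the action lifts to its blow-up. This applies to the singular points over $t=0,\infty$ and to those on their successive blow-ups. Resolving them, we obtain a surface $F$ with a $\mu_p$-action, whose singular points have type $A_{p-1}$ and are not fixed. For $p\ge13$ this surface is $F_p$.
\end{examp}

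\begin{lem}\label{lem:quot}
Let $F$ be as in Example~\ref{ex:K3}, and let $B$ be an abelian variety containing $\mu_p$. Then $X=(B\times F)/\mu_p$ is smooth and $K$-trivial.
\end{lem}
\begin{proof}
The map $B\times F\to X$ is a $\mu_p$-torsor. So $X$ is smooth at the images of smooth points.

At a singular point $xy=z^p$ of $F$, the action is free. The Jacobian ideal $(x,y)$ is stable and has colength $p$, so it is the ideal of the orbit. The orbit is a fiber of $F\to F/\mu_p$, which is flat at this point. Hence the maximal ideal of $F/\mu_p$ at the image is generated by two elements, and $F/\mu_p$ is smooth there. Nearby, $X\to F/\mu_p$ is a $B$-torsor. So $X$ is smooth. Finally, $\omega_X$ pulls back to the trivial bundle $\omega_{B\times F}$.
\end{proof}

\subsection{Uniqueness}
We recall some facts on a smooth K3 surface $W$ with $p\ge5$.
\begin{itemize}
\item[(K1)] $H^0(W,\Omega^1_W)=0$ \cite{RS76}.
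\item[(K2)] The lattice $\mathcal H=H^2_{\rm cris}(W)$ is unimodular, with reduction $H^2_{\rm dR}(W)$. Its Frobenius $\Phi$ multiplies the pairing by $p^2$, semilinearly. We have $\Phi(h)\in p\mathcal H$ if and only if $h$ reduces into $\mathrm{Fil}^1=(\mathrm{Fil}^2)^\perp$. The first Chern class embeds $\NS(W)/p$ into $\mathrm{Fil}^1$ \cite[Section~1]{Ogu79}.
\item[(K3)] If all slopes of $\Phi$ equal $1$, then $\NS(W)$ has rank $22$ \cite{Mau14,Cha13,MP15}. In that case $\NS(W)\otimes\ZZ_p=\mathcal H^{\Phi=p}$, and $\NS(W)$ has discriminant $-p^{2\sigma_0}$ with $\sigma_0\ge1$ \cite{Art74,Ogu79}.
\end{itemize}

\begin{thm}\label{thm:unique}
Let $p\in\{13,17,19\}$. Let $F$ be a K3 surface with exactly one singular point $s$, of type $A_{p-1}$. If $F$ has a nonzero global vector field, then $\Aut^0_F\cong\mu_p$ and $F\cong F_p$.
\end{thm}
\begin{proof}
Let $W\to F$ be the minimal resolution, with exceptional chain $E_1,\dots,E_{p-1}$. Choose formal coordinates at $s$ with $xy=z^p$, such that $x,y,z$ vanish along $E_i$ to orders $i,p-i,1$. Put $c=\sum iE_i$. Then $c^2=-p(p-1)$, so $c\notin p\NS(W)$.

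\medskip\noindent{\bf Step 1.} \emph{We show that $\Aut^0_F\cong\mu_p$ and that $c_1(c)$ spans $\mathrm{Fil}^2$.}

Let $\xi\ne0$ be a vector field and $\omega$ a generator of $\omega_F$. At $s$ the module of derivations has the basis $x\partial_x-y\partial_y$, $\partial_z$, and $\omega$ is a unit times $\frac{dx}x\wedge dz$. So the contraction $\eta=\iota_\xi\omega$ is a $1$-form on $W$ with logarithmic poles along the chain. Its residue along $E_i$ is $bi$, for a constant $b$ which vanishes exactly when $\xi(z)\in\fm_s$. By (K1) we have $b\ne0$. Hence the space of vector fields is one-dimensional, and $\xi(z)$ is a unit. Scale $\xi$ so that $b=1$.

If $f_\alpha$ are local equations of $c$, then the forms $\eta-d\log f_\alpha$ are regular. Hence $c_1(c)\in H^2_{\rm dR}(W)$ is, up to sign, the class of the regular $2$-form $d\eta$. This class is nonzero by (K2), so it spans $\mathrm{Fil}^2$. Since $d\eta$ is the Lie derivative of $\omega$ along $\xi$, the field $\xi$ acts on $\omega$ by a nonzero scalar. Thus $\xi^p\ne0$, and $\xi$ generates a subgroup $\mu_p\subset\Aut^0_F$.

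The stabilizer of $s$ in $\Aut^0_F$ has zero Lie algebra, and the orbit of $s$ lies in the Jacobian subscheme, which has length $p$. So $\Aut^0_F=\mu_p$.

\medskip\noindent{\bf Step 2.} \emph{We show that $\NS(W)=Q\oplus\Lambda$, where $Q=\sum\ZZ E_i$ and $\Lambda=Q^\perp$ has discriminant $\pm p$.}

Let $\mathcal H'=c^\perp\subset\mathcal H$. The vector $c$ is primitive in $\mathcal H$ and $c^2$ has valuation one, so the discriminant of $\mathcal H'$ has valuation one. By Step 1, $\mathcal H'$ reduces into $\mathrm{Fil}^1$. Therefore $\Phi/p$ maps $\mathcal H'$ to itself. It is a semilinear isometry, hence bijective, and so $\mathcal H'$ has a basis of vectors with $\Phi(h)=ph$. Together with $c$, they span a sublattice of $\mathcal H^{\Phi=p}$ of rank $22$ whose discriminant has valuation two. By (K3), $\NS(W)$ has rank $22$ and discriminant $-p^2$.

By Step 1 and (K2), $c\cdot D\equiv0\pmod p$ for all $D\in\NS(W)$. The class $c/p$ generates $Q^\vee/Q$, and the discriminant form is nondegenerate. So the orthogonal projection of $D$ to $Q^\vee$ lies in $Q$. This proves the assertion.

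\medskip\noindent{\bf Step 3.} \emph{We construct an elliptic fibration with a section and a fiber of type $\mathrm I_p$.}

The lattice $\Lambda$ is even and hyperbolic of rank $23-p\ge4$, with discriminant group $\ZZ/p$. Its discriminant form is determined by its signature, by Milgram's formula. So $\Lambda$ depends only on $p$ up to isometry \cite[Corollary~1.13.3]{Nik79}. In particular it is isometric to the corresponding lattice for $F_p$. Hence there are $f,f'\in\Lambda$ with $f^2=0$, $f'^2=-2$ and $f\cdot f'=1$. For $p=13$ we may also assume that $f^\perp/\ZZ f$ contains a root lattice of type $E_7$. Changing signs if necessary, we assume that $f$ is effective.

Let $\Gamma$ be a $(-2)$-curve which is not in $\Lambda$. Write $\Gamma=a+\gamma$ with $0\ne a\in Q$ and $\gamma\in\Lambda$. Then
\begin{equation}\label{eq:gamma}
\gamma^2=-2-a^2\ge0 .
\end{equation}
Also $\gamma$ has non-negative degree against the pullback of an ample divisor on $F$. So $\gamma$ lies in the closed positive cone, and $f\cdot\Gamma=f\cdot\gamma\ge0$. We can therefore make $f$ nef by reflections in $(-2)$-curves which belong to $\Lambda$. Then $|f|$ is an elliptic fibration \cite[Proposition~2.3.10]{Huy16}. It has a section $O$, since $f'$ is effective by Riemann--Roch.

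The chain lies in a fiber. It is disjoint from $O$, because $p\mid O\cdot c$. Let $\Gamma$ be another component of that fiber which meets the chain. By \eqref{eq:gamma} and Zariski's lemma, the fiber is supported on $\Gamma+\sum E_i$. So it has $p$ components, of which $p-1$ form a chain. Hence it has type $\mathrm I_p$.

\medskip\noindent{\bf Step 4.} \emph{We determine the Weierstrass equation.}

The fibration descends to $F$, and $\xi$ descends to its base $\PP^1$. A local equation of the $\mathrm I_p$ fiber has order one along $E_2$, so it does not lie in $(x,y,z^2)$. Thus $\xi$ takes it to a unit. So $\mu_p$ acts on $\PP^1$ and does not fix the point under this fiber. Choose the coordinate $t$ so that the fixed points are $0$ and $\infty$.

The section $O$ lies in the smooth locus of $F$ and has negative normal bundle, so it is $\mu_p$-stable. Therefore the coefficients of the Weierstrass equation $y^2=x^3+a_4(t)x+a_6(t)$ are invariant sections of powers of the conormal bundle of $O$. As polynomials, they are eigenvectors of $t\partial_t$. Their degrees are at most $8$ and $12$, both less than $p$, so they are monomials. Both are nonzero, since there is a multiplicative fiber.

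Write $a_4=\alpha t^i$ and $a_6=\beta t^j$. The discriminant has a zero of order $p$ away from $0$ and $\infty$, and $|3i-2j|\le24$. So $|3i-2j|=p$. After inverting $t$ if necessary and rescaling, we have $3i-2j=p$ and $\alpha=\beta=1$.

The solutions with $i\le8$ are those in \eqref{eq:Fp}, together with $(i,j)=(7,4)$ for $p=13$. The last fibration has singular fibers $\mathrm{IV}^*$, $\mathrm I_{13}$ and $\mathrm{III}$. So the root system of $f^\perp/\ZZ f$ would be $E_6+A_{12}+A_1$, which contains no $E_7$. Hence $F\cong F_p$.
\end{proof}

\section{Structure of $K$-trivial varieties with $\dim a_X(X)\ge\dim X-2$}\label{sec:higher}

\begin{lem}\label{lem:descent}
Let $X$ be a smooth $K$-trivial projective variety, and let $X\to A$ be a fibration onto an abelian variety. Suppose that $X\times_AA'\cong A'\times F$ over $A'$ for an isogeny $A'\to A$.
\begin{itemize}
\item[\rm(1)] If $F$ has a finite \'etale cover by an abelian variety, then so does $X$.
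\item[\rm(2)] If $\Aut^0_F$ is affine, then $X$ has a finite \'etale cover $(B\times F)/H$. Here $B$ is an abelian variety, and $H\subset B$ is an infinitesimal subgroup scheme acting faithfully on $F$.
\end{itemize}
\end{lem}
\begin{proof}
Let $N$ be the identity component of the kernel of $A'\to A$. After the \'etale base change $A'/N\to A$, we may assume that $A=A'/N$. Then $A'\times F\to X$ is an $N$-torsor, and in particular a universal homeomorphism.

(1) Let $\tilde F\to F$ be the given cover. The \'etale cover $A'\times\tilde F\to A'\times F$ is pulled back from an \'etale cover $\tilde X\to X$. The map $A'\times\tilde F\to\tilde X$ is finite and purely inseparable. So an iterate of the relative Frobenius of $A'\times\tilde F$ factors through it, and $\tilde X$ is finite over an abelian variety. Now apply Proposition~\ref{prop:EP}.

(2) The action of $N$ has the form $n\cdot(a,y)=(a+n,\varphi(n,a)y)$ for a morphism $\varphi\colon N\times A'\to\Aut^0_F$. As the target is affine, $\varphi$ factors through $N$. It is then a homomorphism. Take $B=A'/\ker\varphi$ and $H=N/\ker\varphi$.
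\end{proof}

\begin{thm}\label{thm:higher}
Let $p\ge13$, and let $X$ be a smooth $K$-trivial projective variety with $\dim a_X(X)\ge\dim X-2$. Then one of the following holds, where $B$ denotes an abelian variety.
\begin{itemize}
\item[\rm(1)] The morphism $a_X$ is smooth, and $X$ has a finite \'etale cover by $B$ or by $B\times F$ with $F$ a smooth K3 surface.
\item[\rm(2)] We have $p\in\{13,17,19\}$, all closed fibers of $a_X$ are isomorphic to $F_p$, and $X$ has a finite \'etale cover $(B\times F_p)/\mu_p$.
\end{itemize}
\end{thm}
\begin{proof}
Let $F$ be the fiber given by Theorem~\ref{thm:FZ}, or by Theorem~\ref{thm:CWZ} if $\dim X=3$. The generic fiber of $a_X$ is regular and $K$-trivial, and it becomes isomorphic to $F$ over $\overline{k(A)}$. Apply Proposition~\ref{prop:known}(1), Theorem~\ref{thm:surface} and the classification of surfaces. There are three cases.

If $F$ is an abelian variety or a bielliptic surface, Lemma~\ref{lem:descent}(1) gives (1).

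If $F$ is a smooth K3 or Enriques surface, then it has no vector fields by (K1). So Lemma~\ref{lem:descent}(2) applies with $H=0$. Passing to the K3 cover in the Enriques case gives (1).

Otherwise $p\le19$ and $F$ is a K3 surface with one singular point, of type $A_{p-1}$. By Theorem~\ref{thm:unique}, $\Aut^0_F$ is trivial or $\mu_p$, so Lemma~\ref{lem:descent}(2) applies. We have $H\ne0$, because $X$ is smooth and $F$ is not. Hence $H\cong\mu_p$ and $F\cong F_p$.
\end{proof}

By Lemma~\ref{lem:quot}, case (2) occurs in every dimension at least three.

\section{Irregular $K$-trivial threefolds}\label{sec:3folds}

\subsection{Structure theorem}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $X\cong(A'\times F)/H$ as in Theorem~\ref{thm:CWZ}. Dividing by the kernel, we may assume that $H$ acts faithfully on $F$. The singular locus of a terminal threefold is finite, and $A'$ acts on $X$ with orbits of positive dimension. So $X$ is smooth.

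If $\dim F\le1$, then Lemma~\ref{lem:descent}(1) gives type (I). Assume that $\dim F=2$, put $E=A'$, and pass to the \'etale cover $(E\times F)/H^0$. Apply Propositions~\ref{prop:known}(2) and~\ref{prop:rational} to the generic fiber of $a_X$, over the separable closure of $k(A)$. We find that $F$ is integral, and that either it has at most rational double points or it is singular and rational.

If $F$ is smooth, we get type (I) or (II) as in the proof of Theorem~\ref{thm:higher}. If $F$ is singular, then $H^0\ne0$. When $F$ is rational, this is type (IV). Otherwise the minimal resolution of $F$ is $K$-trivial and contains a rational curve, so it is a K3 or an Enriques surface. In the Enriques case we replace $F$ by its canonical \'etale double cover, to which the infinitesimal action lifts. This gives type (III).

Next we show that the types exclude each other. In types (II)--(IV), the normalization of $F$ is a universal homeomorphism, because $E\times F$ is purely inseparable over a normal variety. A resolution of $F$ is simply connected, hence so is $F$. Every \'etale cover of $(E\times F)/H$ therefore has the form $(E'\times F)/H$, and its Albanese fibers are isomorphic to $F$. Every \'etale cover of an abelian threefold is abelian. Since any two \'etale covers of $X$ are dominated by a third, the type is unique.

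Assertion (3) and the ``only if'' parts of (1) and (2) now follow from Theorem~\ref{thm:higher}. For $5\le p\le19$, type (III) occurs by Lemma~\ref{lem:quot}, with $B$ an ordinary elliptic curve. For $p=5,7,11$, type (IV) occurs by Example~\ref{ex:nonnormal} below.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:BB}]
For $p\ge5$ this follows from Theorem~\ref{thm:main}. For $p=2,3$, let $X$ be the product of an elliptic curve and a quasi-bielliptic surface \cite{BM76}. Its Albanese fibers are cuspidal curves. On the other hand, the reduced fibers of any morphism from a threefold of type (I) or (II) to an abelian variety are smooth. So no such threefold is an \'etale cover of $X$.
\end{proof}

\subsection{Examples with non-normal Albanese fibers}
The following construction realizes case (c) in the proof of Theorem~\ref{thm:normal}.

\begin{examp}\label{ex:nonnormal}
For $p=5,7,11$, let $(a,b)=(0,w^2)$, $(w,0)$, $(0,w)$ respectively. Let $U\to\mathbb A^1_{(w)}$ be the minimal regular model of
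\[
y^2=x^3+ax+b .
\]
The fibers over $w\ne0$ are supersingular elliptic curves; denote their union by $U^\circ$. We compactify $U$ in a non-normal way.

\smallskip\noindent\emph{An $\alpha_p$-action.} The form $dw\wedge dx/2y$ generates $\omega_U$. The vector field which corresponds to $dw$ under this form is therefore regular on $U$. Up to sign, it is the vertical field $\xi$ dual to $dx/2y$. Supersingularity gives $\xi^p=0$, so $\xi$ defines an action of $\alpha_p$ on $U$. On $U^\circ$ the action is free, and the quotient map is the relative Frobenius onto
\[
T^\circ\colon\ y_1^2=x_1^3+a^px_1+b^p,\qquad (x_1,y_1)=(x^p,y^p).
\]

Recall that $\alpha_p$-torsors over a smooth variety correspond to locally exact $1$-forms, with the torsor $z^p=\varphi$ corresponding to $d\varphi$ \cite[Proposition~III.4.14]{Mil80}. To find the form $\eta$ of $U^\circ\to T^\circ$, choose a rational function $z$ on $U$, defined over $\mathbb F_p$, with $\xi(z)=1$. Then $dz\equiv dx/2y$ modulo $dw$. The function $\varphi=z^p$ is the pullback of $z$ under the map $T^\circ\to U^\circ$ given by $(x_1,y_1,w)\mapsto(x_1,y_1,w^p)$. This map kills $dw$, so
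\[
\eta=dx_1/2y_1 .
\]

\smallskip\noindent\emph{Extension over $w=\infty$.} Let $T\to\PP^1\setminus\{0\}$ be the minimal regular model of $T^\circ$. Put $h=1/w$, $x_2=h^4x_1$ and $y_2=h^6y_1$. In the three cases the equation becomes
\[
y_2^2=x_2^3+h^2,\qquad y_2^2=x_2^3+hx_2,\qquad y_2^2=x_2^3+h .
\]
So the fiber over $h=0$ has type $\mathrm{IV}$, $\mathrm{III}$, $\mathrm{II}$ respectively. Along each of its components, $h$ has order one, and $x_2$ and $y_2$ have the same order, which is $0$ or $1$. Thus
\[
2\eta=\frac{h^2}{y_2}\,dx_2-4h\,\frac{x_2}{y_2}\,dh
\]
is regular on $T$ and vanishes along this whole fiber. The form $\eta$ is locally exact on $T$, because being closed and being killed by the Cartier operator can be checked generically. So the torsor extends to an $\alpha_p$-torsor $U'\to T$, and $U'$ is singular along the whole fiber $h=0$.

Glue $U$ and $U'$ along $U^\circ$. The result is a proper, integral, non-normal rational surface $F$ with a faithful $\alpha_p$-action. The singular points of the normal surface $F/\alpha_p$ lie in the quasi-projective open set $U/\alpha_p$, hence in an affine open set. By Zariski's criterion \cite[Chapter~IV, \S2]{Kle66}, $F/\alpha_p$ is projective, and so is $F$.

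\smallskip\noindent\emph{The dualizing sheaf.} The form $dw\wedge\eta=-dh\wedge dx_2/2y_2$ generates $\omega_T$. Locally $U'$ is a hypersurface $z^p=\varphi$ in $T\times\mathbb A^1$ with $d\varphi=\eta$. So $\omega_{U'}$ is generated by the residue of $dz\wedge dw\wedge d\varphi/(z^p-\varphi)$. Up to sign this residue is $dw\wedge dz=dw\wedge dx/2y$, which also generates $\omega_U$. Hence $\omega_F\cong\cO_F$.

\smallskip\noindent\emph{The threefold.} Let $E$ be a supersingular elliptic curve, and put $X=(E\times F)/\alpha_p$. The open set $(E\times U)/\alpha_p$ is a free quotient of a smooth variety. The open set $(E\times U')/\alpha_p$ is an $E$-torsor over $T$. So $X$ is smooth and projective. We have $K_X\equiv0$, because $\omega_X$ pulls back to $\omega_{E\times F}$. Since $F$ is rational, the Albanese morphism of $X$ is $X\to E/\alpha_p$. All its closed fibers are isomorphic to the non-normal surface $F$.
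\end{examp}

\end{document}
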